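\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\renewcommand{\P}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ba}{\backslash}
\newcommand{\op}{\operatorname}
\newcommand{\dist}{\op{dist}}
\newcommand{\Res}{\op{Res}}
\renewcommand{\Re}{\op{Re}}
\renewcommand{\Im}{\op{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

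\title[Apollonian circle count beyond the critical line]
{Circle count for Apollonian packings\\ beyond the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of circles of curvature less than $T$ in a bounded or periodic Apollonian packing is $cT^\alpha+O(T^{1-\eta})$, where $\alpha=1.30568\ldots$ and $\eta>0$ is an absolute constant. The best previous error exponent was $(\alpha+1)/2$, and the continuous spectrum of the Laplacian corresponds to the exponent $1$. The proof combines a fractal uncertainty principle for the Apollonian gasket with a mean value theorem on the critical line.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Apollonian circle packings}
Start with four mutually tangent circles, inscribe a circle in each interstice, and continue indefinitely. The result is an Apollonian packing $\P$. We assume that $\P$ is bounded or contains two parallel lines, and we study
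$$N_T(\P):=\#\{C\in\P:\op{Curv}(C)<T\}.$$
In the second case circles are counted modulo the period. Let $\alpha$ be the Hausdorff dimension of the residual set $\Res(\P)$, and let $\mathcal H^\alpha(\Res(\P))$ be its Hausdorff measure, again modulo the period if there is one. Vytnova and Wormell \cite{VW} have proved that $\alpha=1.30568\ldots$.

Kontorovich and Oh \cite{KO} showed that $N_T(\P)\sim c_\P T^\alpha$. Lee and Oh \cite{LO} and, independently, Vinogradov \cite{Vi} obtained a power saving. The constant is $c_\P=c_A\mathcal H^\alpha(\Res(\P))$ with $c_A$ independent of $\P$ (\cite{OS}, \cite{LO}). Our main result is that the error is smaller than $T$ by a power.

\begin{thm}\label{m}
There is an absolute constant $\eta>0$ such that, as $T\to\infty$,
$$N_T(\P)=c_A\cdot\mathcal H^\alpha(\Res(\P))\cdot T^\alpha+O_\P(T^{1-\eta}).$$
\end{thm}

\begin{rmk}\rm
\begin{enumerate}
\item The error exponent in \cite{LO} is $\alpha-\frac2{63}(\alpha-s_1)$, where $s_1$ measures the spectral gap of the Laplacian. Kelmer, Kontorovich and Lutsko \cite{KKL} proved that this gap is maximal, so that the exponent is about $1.296$.
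\item Kontorovich and Lutsko \cite{KL}, together with \cite{KKL}, lowered the exponent to $(3\alpha+2)/5\approx1.183$. The best previous result is due to Edwards \cite{Ed}. For bounded packings he obtained the error $O(T^{(\alpha+1)/2}(\log T)^{1/4})$, where $(\alpha+1)/2\approx1.153$, and the exponent $(\alpha+2)/3\approx 1.102$ in mean square. For smoothed counts, \cite{KL} reaches the exponent $1$.
\item The results of \cite{KL} and \cite{Ed} apply to general Kleinian packings. Our proof is specific to Apollonian ones. In particular it uses $\alpha<4/3$.
\item We do not compute $\eta$, and we do not determine the optimal exponent. That exponent is at least the real part of every pole $s\ne\alpha$ of the series $Z_\P$ below. For integral packings it is also at least $\alpha-1$, since $N_T(\P)$ is constant between consecutive integers.
\end{enumerate}
\end{rmk}

\subsection{The Dirichlet series of a packing}
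We write $s=\sigma+it$ and put
$$Z_\P(s):=\sum_{C}\op{Curv}(C)^{-s},$$
where lines are omitted and circles are taken modulo the period. The line $\sigma=1$ corresponds to the continuous spectrum of the Laplacian. Any error term $O(T^{1-\eta})$ forces a pole-free strip to the left of this line, so the following is a necessary step.

\begin{thm}\label{strip}
The function $Z_\P$ extends meromorphically to $\sigma>1/2$. There is an absolute constant $\eta_1>0$ such that its only pole in $\sigma\ge1-\eta_1$ is a simple pole at $\alpha$, and $Z_\P(s)\ll_\P|t|^4$ for $1-\eta_1\le\sigma\le2$, $|t|\ge1$.
\end{thm}

Theorem \ref{strip} suffices for smoothed counts. The sharp cutoff involves frequencies $|t|$ as large as $T^{\alpha-1}$, where a polynomial bound is of no use. For these we prove a mean value theorem on $\sigma=1$ with a power saving (Theorem \ref{mv}). It amounts to counting pairs of nearby circles with nearly equal curvatures. We compare this count with a similar count at a coarser scale, convert the latter back into a mean value, and iterate.

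\subsection{An uncertainty principle for the gasket}
Let $\cG$ be the residual set of the packing which contains the lines $\Im z=0$, $\Im z=1$ and the circles $C_n=\{|z-n-\frac i2|=\frac12\}$, $n\in\Z$. Let $D[x,x']$ be the closed disc with diameter $[x,x']\subset\R$, and put
$$\Lambda:=\cG\cap D[0,3].$$
We write $E(\delta)$ for the closed $\delta$-neighborhood of a set $E$. For real $t\neq0$ consider the intertwining operator of the principal series of $\op{PSL}_2(\C)$,
$$\cB_tf(y):=\frac{|t|}\pi\int_\C|1+zy|^{-2+2it}f(z)\,dz .$$
Here $dz$ is area, and the integral is defined by analytic continuation in the exponent. The Fourier transform of $|z|^{-2+2it}$ has constant modulus $\pi/|t|$. Hence $\cB_t$ is unitary on $L^2(\C)$, with inverse $\cB_{-t}$.

\begin{thm}\label{fup}
There is $\beta>0$ such that, for small $h>0$ and $|t|\asymp1/h$,
$$\|1_{\Lambda(h^{1-\beta})}\,\cB_t\,1_{\Lambda(h^{1-\beta})}\|_{L^2\to L^2}\ll h^\beta.$$
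\end{thm}

Estimates of this kind were introduced by Dyatlov and Zahl \cite{DZa} in order to obtain essential spectral gaps. Bourgain and Dyatlov \cite{BD} proved them for regular fractal subsets of the line. Cohen \cite{Co} treated sets in higher dimensions which are porous on lines; see also \cite{BF}. Tao \cite[Theorem A.1]{Ta} deduced a gap for convex cocompact groups whose limit set contains no circle. These results do not cover $\cG$, which contains circles at every scale and whose symmetry group has cusps. We use Cohen's multiplier theorem away from the circles of the packing, and the curvature of the circles near them.

\subsection{Organization}
Section \ref{s:geom} bounds the intersections of a gasket with lines and circles. Theorem \ref{fup} is proved in section \ref{s:fup}. In section \ref{s:tr} we express $Z_\P$ through transfer operators and bound these for large $|t|$. Section \ref{s:mv} contains the mean value theorem. Theorems \ref{strip} and \ref{m} are deduced in section \ref{s:count}.

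\section{Geometry of gaskets}\label{s:geom}
\subsection{Notations and preliminaries}
We fix
$$a:=1.306,\qquad\text{so that }\ \alpha<a<4/3.$$
The letters $c$ and $K$ denote small and large positive constants, which may change from one statement to the next. We write $|E|$ for area, or for length when $E$ lies on a curve, and $\la y\ra=1+|y|$. The \emph{spectrum} of a function $g$ is the support of $\hat g(\xi)=\int g(y)e^{-2\pi iy\cdot\xi}dy$.

A \emph{gasket} is the part in $\C$ of a M\"obius image of $\cG\cup\{\infty\}$. Its \emph{circles} are those of the corresponding packing, lines included. They bound disjoint discs, so a ball of radius $R$ meets only $O(1)$ circles of radius at least $R$. All constants in this section are independent of the gasket.

\begin{lem}\label{cov}
Let $Y$ be a gasket, $B$ a ball of radius $R$, and $0<\delta\le R$. Then $Y\cap B$ is covered by $O((R/\delta)^a)$ balls of radius $\delta$. In particular, $B$ contains a ball of radius $\nu_0R$ disjoint from $Y$, where $\nu_0>0$ is absolute.
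\end{lem}
\begin{proof}
By Fraser \cite{Fr}, the Assouad dimension of the limit set of a non-elementary geometrically finite group is the maximum of the critical exponent and the ranks of the cusps. Here this is $\max(\alpha,1)<a$, which gives the bound for one bounded gasket. The bound is invariant under similarities, so it remains to consider $z\mapsto1/z$. On each dyadic annulus about $0$ this map is uniformly bi-Lipschitz after scaling. The ball $B$ either meets $O(1)$ such annuli or lies in $B(0,3R)$, and in the latter case we sum a geometric series. The last claim follows because $a<2$.
\end{proof}

\subsection{Slices}
For a gasket $Y$ and a line segment $J$, put
$$\theta(J):=\min\Big(|J|,\ \inf_C\sup_{x\in J}\dist(x,C)\Big),$$
where $C$ runs over the circles of $Y$. We will use the Remez inequality for a polynomial $q$ of degree at most two:
\be\label{remez}|\{x\in J:|q(x)|<\lambda\sup\nolimits_J|q|\}|\ll\lambda^{1/2}|J|.\ee

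\begin{lem}\label{hole}
For every $K$ there is $\nu>0$ such that $\theta(J)\ge|J|/K$ implies $J\not\subset Y(\nu|J|)$.
\end{lem}
\begin{proof}
First, a circular arc contained in a gasket lies on one of its circles. Indeed, a gasket is a finite union of closed pieces of arbitrarily small spherical diameter which meet only at points of tangency. So the arc has such a point in its interior. Sending this point to $\infty$, we get a half-line in $\cG$. It is horizontal and avoids the interiors of the $C_n$, so it lies on one of the two lines.

Suppose now that $J=[0,1]\subset Y_n(1/n)$ and $\theta(J)\ge1/K$ for gaskets $Y_n=g_n\cG$. Fix $p\in\bH^3$. The points $g_n^{-1}p$ stay at bounded distance from the convex hull of $\cG$. The symmetry group of $\cG$ is geometrically finite and acts transitively on the points of tangency. So, after changing $g_n$ by symmetries and passing to a subsequence, either $g_n$ converges to some $g$, or the height of $g_n^{-1}p$ tends to infinity. In the first case $J\subset g\cG$, so $J$ lies on a circle of $g\cG$. In the second case $Y_n$ lies between two of its circles which, along a subsequence, converge to a single circle, and this circle contains $J$. In both cases $\theta(J)\to0$, a contradiction.
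\end{proof}

The next proof uses a drift inequality in the manner of Eskin and Margulis \cite{EM}.

\begin{lem}\label{line}
There is $c\in(0,1)$ such that, for every segment $J$ and $0<\delta<1$,
$$|J\cap Y(\delta|J|)|\ll\delta^c\,(|J|/\theta(J))^{1/4}\,|J|.$$
\end{lem}
\begin{proof}
Put $f(J)=(|J|/\theta(J))^{1/4}$ and divide $J$ into $L$ equal segments $J'$. A circle $C$ of radius less than $|J|$ has $\sup_{J'}\dist(\cdot,C)\gg|J'|/L$. Only $O(1)$ other circles come within $|J|$ of $J$, and the distance to each of them is comparable on $J$ to the modulus of a quadratic polynomial. By \eqref{remez}, the average of $f(J')$ is $O(L^{-1/4}f(J)+L^{1/4})$. Fix $L$ and $b$ so that this average is at most $f(J)/2+b$. Then, for any $m\ge1$, the average of $f$ over the $L^m$ equal parts of $J$ is at most $f(J)/2+2b$.

Call a segment $J'$ \emph{alive} if it meets $Y(|J'|)$. By Lemma \ref{hole} we can fix $m$ so that one of the $L^m$ parts is not alive whenever $f(J)\le8b$. Put $A=12bL^m$. The average of $(f+A)1_{\rm alive}$ over the parts is at most $(1-\frac12L^{-m})A$ if $f(J)\le8b$, and at most $\frac34f(J)+A$ otherwise. In both cases it is at most $(1-\kappa)(f(J)+A)$ for a fixed $\kappa>0$. A point of $J\cap Y(L^{-mk}|J|)$ lies in an alive segment at each of the first $k$ subdivisions. These points therefore have measure at most $(1-\kappa)^k(f(J)+A)|J|$.
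\end{proof}

\begin{lem}\label{slice}
Fix $c_0>0$. Let $D$ be a line or a circle of radius at least $c_0$, let $E\subset\C$ be closed, and let $\delta$ be small. Suppose that no arc of $D$ of length $c_0$ which meets $E$ is contained in $C(\delta)$ for a circle $C$ of $Y$. Then
$$|D\cap E\cap Y(\delta^{3/2})|\ll\delta^c\,|D\cap E(c_0)\cap Y(2\delta)|.$$
\end{lem}
\begin{proof}
Let $c$ be as in Lemma \ref{line}. Cut $D$ into arcs $J$ with lengths in $[\delta/2,\delta]$, and keep those which meet $E\cap Y(\delta^{3/2})$. They lie in $E(c_0)\cap Y(2\delta)$, and each is within $O(\delta^2)$ of its chord $J^*$. If $\theta(J^*)\ge\delta^{1+c}$, Lemma \ref{line} gives $|J\cap Y(\delta^{3/2})|\ll\delta^{c/4}|J|$.

Otherwise $J\subset C(2\delta^{1+c})$ for a circle $C$ of $Y$, whose radius must be at least $\delta$. Let $I$ be the component of $D\cap C(\delta)$ containing $J$. By hypothesis $|I|<c_0$. So $I\subset E(c_0)$, and the endpoints of $I$ are at distance $\delta$ from $C$. In a rational parametrization of $I$, the distance to $C$ is comparable to the modulus of a quadratic polynomial. Thus $|I\cap C(2\delta^{1+c})|\ll\delta^{c/2}|I|$ by \eqref{remez}. Every point lies in $I$ for $O(1)$ of the pairs $(C,I)$, so summing proves the lemma with exponent $c/4$.
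\end{proof}

\section{The uncertainty principle}\label{s:fup}
\subsection{Two local estimates}
The first estimate will be used near the circles of a gasket.

\begin{lem}\label{circ}
Let $X$ be a gasket and let $g\in L^2(\R^2)$ have spectrum in $X(1)$. If $C$ is any circle with center $y_C$ and radius $R\ll1$, and $0<\delta\le R$, then
$$\int_{C(\delta)}|g|^2\ll(\delta/R)^{1/9}\int\la(y-y_C)/R\ra^{-8}|g(y)|^2dy.$$
\end{lem}
\begin{proof}
Rescale so that $C$ is the unit circle, and multiply $g$ by a Schwartz function which has compact spectrum and is at least $1$ on $B(0,2)$. The spectrum now lies in $X'(K)$ for a gasket $X'$. We may assume $\delta<1/10$. By duality we need $\int_{X'(K)}|\hat G|^2\ll\delta^{1/9}\|G\|_2^2$ for $G$ supported in $C(\delta)$.

The Stein--Tomas theorem \cite[Ch.~IX]{St} gives $\|\hat G\|_6\ll\delta^{1/2}\|G\|_2$ for $G$ supported in $C(2\delta)$. For a ball $B$ of radius $1/\delta$, Lemma \ref{cov} and H\"older's inequality then give
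$$\int_{X'(K)\cap B}|\hat G|^2\ll\delta^{1-2a/3}\|G\|_2^2\le\delta^{1/9}\|G\|_2^2 .$$
Apply this to $\phi_B\hat G$, where $\phi_B$ is a Schwartz function adapted to $B$ with spectrum in $B(0,\delta)$, and sum over a boundedly overlapping cover of the plane by such balls.
\end{proof}

Away from the circles we use the higher dimensional Beurling--Malliavin theorem.

\begin{thm}[Cohen \cite{Co}]\label{bm}
Let $\omega:\R^2\to(-\infty,0]$ vanish for $|y|\le2$ and satisfy
$$|\partial^j\omega(y)|\le|y|^{1-|j|}\quad(|j|\le3),\qquad
\int_0^\infty\Big(\sup_{|y|=r}\int_{1/2}^2|\omega(xy)|\,dx\Big)\frac{dr}{1+r^2}\le1.$$
For every $\nu>0$ there is $\Psi\in L^2(\R^2)$ with spectrum in $B(0,\nu)$ such that $|\Psi|\ge1/2$ on $B(0,c)$ and $|\Psi|\le Ke^{c\omega}$ everywhere. Here $c$ and $K$ depend only on $\nu$.
\end{thm}

The point of the next lemma is that thinness along rays is required only at some scales, which need not be consecutive.

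\begin{lem}\label{loc}
Fix $\nu>0$. Let $\e,\tau>0$ be small, and let $S\subset[2,N]$ be a set of $n_0=\lceil\tau^{-3}\e^{-1}\rceil$ integers. Let $Z\subset\R^2$ be such that, for each $k\in S$, every ray from $0$ meets $Z(\tau2^{k+1})\cap B(0,2^{k+2})$ in length at most $\e2^k$. Let $g\in L^2(\R^2)$, and suppose that every unit ball contains a ball of radius $2\nu$ on which $\hat g=0$. Then
$$\int_{B(0,c\e)}|g|^2\ll\e^8\int\la y\ra^{-8}|g|^2+\exp(2^{N+1})\int_{B(0,2^{N+1})\setminus Z(\tau)}|g|^2,$$
with constants depending only on $\nu$.
\end{lem}
\begin{proof}
\emph{Step 1: decay on $Z$.} Let $Z_k=Z(\tau2^k)\cap\{2^k\le|y|\le2^{k+1}\}$. Choose $0\le\chi_k\le1$ equal to $1$ on $Z_k$, supported in $Z_k(\tau2^k)$, with $\partial^j\chi_k\ll(\tau2^k)^{-|j|}$. Put $\omega=-c_1\tau^3\sum_{k\in S}2^k\chi_k$. The integral in Theorem \ref{bm} is $O(c_1\tau^3\e n_0)=O(c_1)$, so the theorem applies if $c_1$ is small. We obtain a bounded $\Psi$ with spectrum in $B(0,\nu/2)$ such that $|\Psi|\ge1/2$ on $B(0,c)$ and $|\Psi|\ll\exp(-c_2\tau^32^k)$ on $Z_k$ for $k\in S$.

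\emph{Step 2: trading growth for concentration.} Fix a nonzero even smooth function $0\le W_0\le1$ supported in $1<|x|<2$. For a small $c_3\le \min(c_2,1)$ put
$$W(x)=c_3\tau^3\sum_{k\in S}2^kW_0(x/2^k).$$
Let $u(z)$ be $\nu|\Im z|$ plus the Poisson extension of $W$ to the two half-planes. Then $\Delta u=2\pi n(x)\,dx$, a measure on $\R$, where
$$n(x)=\frac1\pi\,\partial_yu(x+i0)=\frac\nu\pi+c_3\tau^3\sum_{k\in S}\varpi(x/2^k).$$
Here $\varpi$ is a fixed bounded continuous function which is positive off the support of $W_0$. For each $x$ at most one term of the sum is negative. Hence, if $c_3$ is small, $0\le n\ll1/\e$ on $\R$ and $n\asymp1/\e$ on $[-1,1]$. Moreover
$$u(z)=\int_0^\infty\log|1-z^2/x^2|\,n(x)\,dx,$$
since the right side minus $u$ is harmonic, even, bounded above by $O(|z|)$, and zero at $0$.

Let $m(x)=\max(0,\int_0^xn-3)$, choose $x_j>0$ with $m(x_j)=j$, and set $p(z)=\prod_{j\ge1}(1-z^2/x_j^2)$. As a function of $x>0$, $\log|1-z^2/x^2|$ decreases to a value at least $\log(|\Im z|/|z|)$ and afterwards is nondecreasing with limit $0$. Integrating by parts, as in \cite[Ch.~X]{Ko}, we get
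$$\log|p(z)|\le\int_0^\infty\log|1-z^2/x^2|\,dm(x)+\log\frac{|z|}{|\Im z|}.$$
The measure $dm$ is $n\,dx$ with a mass $3$ removed from an interval $[0,O(\e)]$. So $|p(z)|\ll e^{u(z)}(\e/|z|)^6|z|/|\Im z|$ for $|z|\ge1$. As the zeros of $p$ are real, $|p(x)|\le|p(x+i\e)|$. Also $u(x+i\e)\le W(x)+O(1)$, because $\partial_yu\ll1/\e$. Thus $p$ has exponential type at most $\nu$, and
$$|p(x)|\ll(\e/|x|)^4e^{W(x)}\qquad(x\in\R,\ |x|\ge1).$$
Since $x_j\gg j\e$, we have $|p|\ge1/2$ on $[-c\e,c\e]$.

\emph{Step 3.} By the Paley--Wiener theorem, the bounded function $\Phi(y)=\Psi(y)p(|y|)$ has spectrum in $B(0,\nu)$. We have $|\Phi|\ge1/4$ on $B(0,c\e)$. For $|y|\ge1$ we have $\Phi\ll(\e/|y|)^4$, except on a subset of $B(0,2^{N+1})\setminus Z(\tau)$, where $\Phi\ll\exp(2^N)$.

Write $g\Phi=g_1+g_2$, where $g_1$ is the restriction to $B(0,1)$. The Fourier transform of $g\Phi$ vanishes on a set $U$ which contains a ball of radius $\nu$ in every unit ball. For such $U$, and any $g_1$ supported in $B(0,1)$, the Logvinenko--Sereda theorem (see \cite{Kv}) says that $\|g_1\|_2\ll_\nu\|\hat g_1\|_{L^2(U)}$. As $\hat g_1=-\hat g_2$ on $U$, we get $\|g_1\|_2\ll\|g_2\|_2$, which proves the lemma.
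\end{proof}

\subsection{The Fourier transform}
\begin{prop}\label{lin}
There is $\beta_0\in(0,1)$ with the following property. Let $X,Y$ be gaskets, and let $\lambda(y)$ be the minimum of $1$ and the distance from $y$ to the circles of $Y$ of radius at least $1$. If $g$ has spectrum in $X(1)$, then
$$\int_{Y(\delta)}\lambda|g|^2\ll\delta^{\beta_0}\|g\|_2^2\qquad(0<\delta<1),$$
with an absolute implied constant.
\end{prop}
\begin{proof}
Assume $\|g\|_2=1$. Put $d\mu=\lambda|g|^2dy$, $r_j=2^{-j}$, and
$$A_j=\mu(Y(r_j)),\qquad B_j=r_j^{1/20}+\int\la\dist(y,Y)/r_j\ra^{-1/20}d\mu .$$
For $i\le j$ we have $B_j\le B_i\le2^{(j-i)/20}B_j$. Suppose that $y_l\in Y(2r_j)$ are points of which at most $M$ lie in any ball of radius $r_j$. Since $\lambda$ is $1$-Lipschitz,
\be\label{sumw}
\sum_l(\lambda(y_l)+r_j)\int\la(y-y_l)/r_j\ra^{-8}|g|^2\ll MB_j .
\ee

Let $L$ be large, and let $F_j$ be the union of the sets $C(r_j/L)$ over the circles of $Y$ of radius at least $r_j$. The circles of radius at least $1$ contribute at most $r_j/L$ to $\mu(F_j)$. By Lemma \ref{circ} and \eqref{sumw}, those with radius in $[r_i,2r_i)$, $1\le i\le j$, contribute $O((r_j/Lr_i)^{1/9}B_i)$. Hence
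\be\label{flat}\mu(F_j)\ll L^{-1/9}B_j.\ee

If $y\notin F_i$, every segment $J$ of length $4r_i$ starting at $y$ has $\theta(J)\ge r_i/L$. Given a small $\e$, Lemma \ref{line} therefore provides $\tau=\tau(L,\e)$ such that $|J\cap Y(2\tau r_i)|\le\e r_i$ for all these segments. Let $n_0$ be as in Lemma \ref{loc}, let $N=2n_0+1$, and let $j$ be large.

By \eqref{flat}, the points which lie in $F_{j-k}$ for at least $n_0$ values of $k\in[2,N]$ have $\mu$-measure $O(L^{-1/9}B_{j-N})$. Among the remaining points of $Y(r_j)$ choose a maximal $c\e r_j$-separated set $\{y_l\}$. Lemma \ref{loc} applies to $g(y_l+r_j\,\cdot)$, with $Z=(Y-y_l)/r_j$ and with $\nu=\nu_0/4$ from Lemma \ref{cov}. Multiply its conclusion by $\lambda(y_l)+r_j$ and sum over $l$, using \eqref{sumw} with $M\ll\e^{-2}$. We obtain
\be\label{rec}
A_j\le K_0(L^{-1/9}+\e^6)B_{j-N_1}+K_1(A_{j-N_1}-A_{j+N_1}+r_j)\qquad(j\ge N_1),
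\ee
where $K_0$ is absolute and $N_1,K_1$ depend only on $L$ and $\e$.

For $\beta_0\le\min(1/40,1/N_1)$ and $H>1$, let $v_j=\min(2^{\beta_0j},H2^{-\beta_0j})$ and $\Sigma=\sum_{j\ge0}v_jA_j<\infty$. Since $B_j\ll r_j^{1/20}+\sum_{0\le i\le j}2^{-(j-i)/20}A_i$, we have $\sum v_jB_j\ll1+\Sigma$. Summing \eqref{rec} against $v_j$ gives
$$\Sigma\le O\big(L^{-1/9}+\e^6+K_1N_1\beta_0\big)\Sigma+O_{L,\e}(1),$$
where the first implied constant is absolute. Choose $L$ and $\e$, and then $\beta_0$, so that the coefficient of $\Sigma$ is at most $1/2$. Letting $H\to\infty$ gives $A_j\ll2^{-\beta_0j}$.
\end{proof}

\subsection{Proof of Theorem \ref{fup}}
We introduce the discs
$$\Omega_0=D[0,3]\ \subset\ \Omega=D[-\tfrac18,4]\ \subset\ \Omega^+=D[-\tfrac16,5].$$
On $\Omega^+\times\Omega^+$ the function $P(z,y):=|1+zy|^2$ does not vanish, and
\be\label{grad}
\partial_z\log\frac{P(z,y)}{P(z,y')}=\frac{y-y'}{(1+zy)(1+zy')}.
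\ee
Put $\mathsf n(E,F)=\|1_F\cB_t1_E\|$. It is symmetric in $E,F$ and subadditive in each. Write $\Lambda'=\Lambda(h^{1-\beta})$. We will fix a small $\gamma>0$ in Step 3, and then take $\beta$ much smaller than $\gamma\beta_0$.

\emph{Step 1: linearization.} Let $F\subset\Lambda'$, let $h^{1-2\gamma}\le R\ll1$, and let $\delta=h^{\gamma'}$ with $0<\gamma'\le\gamma$. Take a cutoff $0\le \chi\le1$ equal to $1$ on $F$, supported in $F(R\delta)$, and smooth at scale $R\delta$. By \eqref{grad} and integration by parts, the kernel of $\cB_t^*\chi\cB_t$ at $z,z'\in\Omega$ is $O_k(h^{-2}(h/R\delta|z-z'|)^k)$ for every $k$. By almost orthogonality we may therefore restrict $\Lambda'$ to a ball of radius $h/R\delta$, if we replace $F$ by $F(R\delta)$ and allow a factor $h^{-\beta/2}$ and an error $O(h^2)$. Repeating this with the two sides exchanged, and with a cutoff at scale $h/R$, gives
$$\mathsf n(\Lambda',F)\ll h^{-\beta}\sup_{z_0,y_0\in\Omega}\mathsf n\big(\Lambda'(h/R)\cap B(z_0,2h/R\delta),\ F(R\delta)\cap B(y_0,R)\big)+h.$$
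The M\"obius maps $u=(z-z_0)/(1+zy_0)$ and $v=(y-y_0)/(1+z_0y)$ are uniformly bi-Lipschitz on $\Omega$, and
$$1+zy=\frac{(1+zy_0)(1+z_0y)}{1+z_0y_0}\,(1+uv).$$
On the two balls $|uv|\ll h/\delta\le h^{1/2}$. So $|1+uv|^{-2+2it}$ is $e^{2it\Re(uv)}$ times an amplitude with bounded derivatives in the variables $uR\delta/h$ and $v/R$. We separate the variables in the amplitude by a Fourier series. What remains is the Fourier transform $\mathcal F$ between the variables $-tR\bar u/\pi$ and $v/R$. In the first variable, $\Lambda'(h/R)$ lies in the $O(h^{-\beta})$-neighborhood of a gasket, which is covered by the unit neighborhoods of $O(h^{-2\beta})$ gaskets. Therefore
\be\label{red}
\mathsf n(\Lambda',F)\ll h^{-3\beta}\sup_{X,y_0}\|1_{F'}\mathcal F1_{X(1)}\|+h,\qquad F'=R^{-1}v\big(F(R\delta)\cap B(y_0,R)\big),
\ee
where $X$ runs over all gaskets.

\emph{Step 2: away from finitely many circles.} Put $R_0=h^{1-2\gamma}$, $\delta_0=h^\gamma$ and $\delta_1=\delta_0^{\beta_0/2}$. Let $\mathcal C$ be the finite set of circles of $\cG$ which meet $\Omega_0(1/100)$ and are not contained in $\Omega$.

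First let $F$ consist of the points of $\Lambda'$ at distance at least $\delta_1R_0$ from all circles of radius at least $R_0$. Apply \eqref{red} with $\delta=\delta_0$ and $R=KR_0$, $K$ large. For the gasket $Y=R^{-1}v(\cG)$ we have $F'\subset Y(O(\delta_0))$, and $\lambda\gg\delta_1$ on $F'$. By Proposition \ref{lin}, the supremum in \eqref{red} is $O(\delta_1^{1/2})$.

Next, for $R=2^jR_0\ll1$, let $F$ consist of the points of $\Lambda'$ within $\delta_1R$ of a circle outside $\mathcal C$ with radius in $[R,2R)$. Apply \eqref{red} with this $R$ and $\delta=\delta_1$. Then $F'$ lies within $O(\delta_1)$ of $O(1)$ circles of radius $\asymp1$. By Lemma \ref{circ}, the supremum is $O(\delta_1^{1/18})$.

There are $O(\log(1/h))$ sets $F$ in all, so they contribute $O(h^\beta)$ if $\beta$ is small. All other points of $\Lambda'$ lie within $R_0$ of a circle in $\mathcal C$. By symmetry, it remains to bound $\mathsf n(\Lambda'\cap C(R_0),\Lambda'\cap C'(R_0))$ for $C,C'\in\mathcal C$.

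\emph{Step 3: two fixed circles.} Let $z(x)$ and $y(x')$ be arclength parametrizations of $C$ and $C'$, and put $\phi(x,x')=\log P(z(x),y(x'))$. Suppose that $\partial_x\partial_{x'}\phi$ vanished on an open set. Then, for any two distinct points $z,\tilde z$ of some arc of $C$, the ratio $|y+1/z|/|y+1/\tilde z|$ would be constant on an arc of $C'$. So $-1/z$ and $-1/\tilde z$ would be mirror images in $C'$ for all such pairs, which is absurd.

By Phong and Stein \cite{PS}, an operator on $L^2(\R)$ with kernel $e^{it\phi}$ times a fixed smooth compactly supported cutoff has norm $O(|t|^{-c_4})$ for some $c_4\in(0,1/2]$, provided $\phi$ is real analytic and $\partial_x\partial_{x'}\phi$ does not vanish on any open set. Use coordinates $(x,\xi)$ and $(x',\xi')$, where $|\xi|,|\xi'|\le R_0$ are the signed distances to $C$ and $C'$. For fixed $\xi,\xi'$, the kernel of $\cB_t$ is $h^{-1}e^{it\phi}$ times an amplitude of $C^2$ norm $O(h^{-4\gamma})$. Expand this in a Fourier series and integrate in $\xi,\xi'$. The norm is $O(h^{-1}R_0h^{c_4-4\gamma})=O(h^{c_4-6\gamma})$. Taking $\gamma=c_4/7$ finishes the proof.\qed

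\section{Transfer operators}\label{s:tr}
\subsection{A self-dual continued fraction}
The Apollonian gasket was described by an infinite iterated function system in \cite{MU}, and Pollicott \cite{Po} studied $Z_\P$ through the associated transfer operators. We need a version of this system which coincides with its dual.

A \emph{letter} is a pair $\ell=(n,e)$ with $n\ge1$ an integer and $e\in\{0,1\}$. Put
$$\psi_{n,0}(z)=\frac1{n+\bar z},\qquad\psi_{n,1}(z)=\frac1{n+z-i}.$$
Thus $\psi_{n,e}(z)=\iota(n+\kappa^ez)$, where $\iota(z)=1/\bar z$ and $\kappa(z)=\bar z+i$. Both $\iota$ and $\kappa$ permute the set consisting of $C_0$, $C_1$ and the two lines, so every $\psi_\ell$ preserves $\cG\cup\{\infty\}$. Also $\psi_\ell(\Omega^+)\subset\Omega_0\cap B(0,2/n)$ and $|\psi_\ell'|<2$ on $\Omega^+$.

For a word $w=\ell_1\cdots\ell_k$, possibly empty, let $\bar w$ be the reversed word and put
$$\psi_w=\psi_{\ell_1}\circ\cdots\circ\psi_{\ell_k},\qquad r_w=|\psi_w'(0)|,\qquad x_w=\psi_w(0),\qquad y_w=x_{\bar w}.$$
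Note that $x_w,y_w\in\Lambda$. For a letter, $P(\psi_\ell z,y)/|\psi_\ell'(z)|$ equals $|n+\bar z+y|^2$ or $|n-i+z+y|^2$, and so is symmetric in $z$ and $y$. By induction,
\be\label{dual}
\frac{P(\psi_wz,y)}{|\psi_w'(z)|}=\frac{P(z,\psi_{\bar w}y)}{|\psi_{\bar w}'(y)|}.
\ee
Taking $y=0$ gives
\be\label{der}
r_{\bar w}=r_w,\qquad|\psi_w'(z)|=r_wP(z,y_w)^{-1},\qquad r_{wv}\asymp r_wr_v .
\ee
In particular every derivative of $\psi_w$ is $O(r_w)$ on $\Omega^+$.

Let $\Delta_0$ be the interstice with vertices $0$, $1$, $(1+i)/2$. Then $\iota\Delta_0$ is the part of the strip to the right of $C_1$. It consists of the discs bounded by $n+C_1$ and the interstices $n+\kappa^e\Delta_0$, $n\ge1$. Since $\kappa C_1=C_1$, the map $w\mapsto\psi_w(C_1)$ is two-to-one from the nonempty words onto the circles inside $\Delta_0$. The circle $\psi_w(C_1)$ has radius $\asymp r_w$ and lies within $O(r_w)$ of $x_w$.

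From now on $\rho$ denotes a power of $2$, and $\cA_\rho=\{w:\rho\le r_w<2\rho\}$. This set is empty unless $\rho\ll1$. By Lemma \ref{cov}, for any ball $B$ of radius $R\ge\rho$,
\be\label{count}
\#\{w\in\cA_\rho:x_w\in B\}=\#\{w\in\cA_\rho:y_w\in B\}\ll(R/\rho)^a.
\ee

\subsection{Reduction to sums over words}
Call $Q(z)=|1+xz|^2-r^2|z|^2$ the \emph{form} of the disc $B=B(x,r)$, and call it \emph{admissible} if $B\subset\Omega_0$. We allow $r=0$, so $P(\cdot,x)$ is admissible for $x\in\Omega_0$. Admissible forms satisfy $Q\asymp1$ on $\Omega^+$, and all our estimates are uniform over them. Put
$$Q_w=\frac{Q\circ\psi_w}{|\psi_w'|},\qquad T_wf=|\psi_w'|^s\,f\circ\psi_w,\qquad\zeta(s,y)=\sum_wQ_w(y)^{-s}.$$
Then $T_{wv}=T_vT_w$ and $T_wQ^{-s}=Q_w^{-s}$. By \eqref{count} the series converges for $\sigma>a$ and $y\in\Omega$.

Let $m_y(z)=z/(1+zy)$, so that $|m_y'|=P(\cdot,y)^{-1}$. If $r>0$, the circle $m_y(\partial B)$ has curvature $Q(y)/r$. By \eqref{dual}, $m_y\circ\psi_{\bar w}$ is $m_{\psi_wy}$ followed by a similarity of ratio $|\psi_w'(y)|$. So $Q_w(y)/r$ is the curvature of $m_y\psi_{\bar w}(\partial B)$. In particular $Q_w$ is a constant multiple of the form of $\psi_{\bar w}(B)$; for $r=0$ this is \eqref{dual} itself. Hence, on $\Omega$,
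\be\label{Qw}
Q_w\asymp1/r_w,\qquad\log Q_w=\text{const}+\log P(\cdot,y_w)+O_{C^2}(r_w).
\ee

\begin{lem}\label{reduce}
Let $Q$ be the form of the disc bounded by $C_1$. Up to finitely many terms, $Z_\P(s)$ is a finite sum of series
$$\tfrac12\,b^s\sum_\ell|\psi_\ell'(y_0)|^s\,\zeta(s,\psi_\ell y_0),\qquad b>0,\quad\Re y_0\ge0.$$
Here $\psi_\ell y_0\in\Omega_0$, and $\sum_\ell|\psi_\ell'(y_0)|^\sigma<\infty$ for $\sigma>1/2$.
\end{lem}
\begin{proof}
We claim that all but finitely many circles lie in a finite set of non-overlapping interstices, each similar to some $m_{y_0}(\Delta_0)$ with $\Re y_0\ge0$. In the periodic case two copies of $\Delta_0$ suffice. In the bounded case, take the interstices of a generation so high that the closed discs which contain them and are bounded by the circles through their vertices miss $\infty$. Each is the image of the interstice with vertices $0,i,\infty$ in the right half-plane under a M\"obius map $g$, whose pole $-1/y_0$ has negative real part. We can choose $g$ so that $g\Delta_0$ is any of its three sub-interstices. This proves the claim.

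The curvatures in $m_{y_0}(\Delta_0)$ are the numbers $2Q_w(y_0)$ with $w$ nonempty, each circle occurring twice. Now split off the last letter of $w$.
\end{proof}

For small $\tau>0$, call a word $w\ell$ with $w\in\cA_\rho$ and $\ell=(n,e)$ \emph{terminal} if $n^2\ge\rho/\tau$. Let $W^\circ(\tau)$ be the set of words with no terminal prefix, where a word counts as a prefix of itself. Let
\be\label{W}
W(\tau)=\bigsqcup_\rho\{w\ell:\ w\in W^\circ(\tau)\cap\cA_\rho,\ n^2\ge\rho/\tau\}.
\ee
Every word outside $W^\circ(\tau)$ has exactly one prefix in $W(\tau)$. We have $r_w\gg\tau$ on $W^\circ(\tau)$ and $r_w\ll\tau$ on $W(\tau)$. Summing first over $n$ and then using \eqref{count}, we find
\be\label{triv}
\sum_{w\in W(\tau)\cup W^\circ(\tau)}r_w^\sigma\ll\tau^{\sigma-a}\qquad(0.501\le\sigma\le1).
\ee
In particular this sum is $O(\tau^{-1/2})$ for $5/6\le\sigma\le2$. Put
$$S_\tau=\sum_{w\in W^\circ(\tau)}T_w,\qquad M_\tau=\sum_{w\in W(\tau)}T_w .$$
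For $\sigma>a$ we then have $\sum_wT_w=S_\tau(1-M_\tau)^{-1}$.

\subsection{Bounds at high frequency}
In this subsection $h$ is small, $\frac14\le h|t|\le4$ and $5/6\le\sigma\le2$. We use the norms
$$\|f\|_{(k)}=\sum_{|j|\le k}\|(h\partial)^jf\|_{L^2(\Omega)},\qquad|f|_k=\max_{|j|\le k}\sup_\Omega|(h\partial)^jf| .$$
The passage from an uncertainty principle to a bound for transfer operators follows the idea of Dyatlov and Zworski \cite{DZw}. Because of the cusp, the last letter of a word in $W(h)$ can be arbitrarily large, and we treat it separately.

\begin{lem}\label{ls}
Let $\cA$ be a set of letters, or a set of words with $r_w\gg h$. Then
$$\Big\|\sum_{w\in\cA}T_wf\Big\|_{(k)}\ll_k(1+h^{2\sigma-2})\log(1/h)\,\|f\|_{(k+5)}.$$
\end{lem}
\begin{proof}
Discard the empty word and consider $\cA\cap\cA_\rho$. Put $m=\min(h/\rho,\rho^{-1/2})$ if $\cA$ consists of letters and $\rho<h$, and $m=1$ otherwise. A ball of radius $\rho+h$ contains $x_w$ or $y_w$ for only $O(m)$ of these words. This follows from \eqref{count}, and from $x_\ell=y_\ell\in\{1/n,1/(n-i)\}$.

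Fix a smooth $\chi_0$ supported inside $\Omega^+$ and equal to $1$ on $\Omega$. For $|j|\le k$, use \eqref{der} to write $\chi_0(h\partial)^jT_wf=P(\cdot,y_w)^{-it}F_w$. Then
$$N_w:=\sum_{|i|\le3}\Big(\frac h{\rho+h}\Big)^{|i|}\|\partial^iF_w\|_2\ll\frac{\rho^\sigma}{\rho+h}\sum_{|i|\le k+5}\|(h\partial)^if\|_{L^2(\Omega\cap B(x_w,K(\rho+h)))}.$$
This is a change of variables if $\rho\ge h$, and the Sobolev inequality at scale $h$ if $\rho<h$. By \eqref{grad} and three integrations by parts, the inner product of the terms for $w$ and $v$ is $O(\la(y_w-y_v)/(\rho+h)\ra^{-3}N_wN_v)$. By Schur's test, the sum over $\cA\cap\cA_\rho$ has norm $O(m\rho^\sigma(\rho+h)^{-1}\|f\|_{(k+5)})$. The coefficient is $O(\rho^{\sigma-1})$ for $\rho\ge h^2$ and $O(\rho^{\sigma-1/2}/h)$ for $\rho<h^2$. It remains to sum over $\rho$.
\end{proof}

\begin{lem}\label{rep}
Let $\e>0$ and let $N$ be even and large in terms of $\e$. Suppose that $G=\sum_wP(\cdot,y_w)^{-it}F_w$ on $\Omega$, and put $A=\sum_w\|F_w\|_{C^N(\Omega)}$. Then there is $g$ supported in $\Lambda(h^{1-\e})$ such that $\|g\|_2\le\|G\|_{(0)}$ and
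$$G=\cB_{-t}\,g+O(h^{20}A)\quad\text{on }\Omega_0(1/100).$$
\end{lem}
\begin{proof}
Fix a smooth $0\le\chi_1\le1$ supported inside $\Omega$ and equal to $1$ on $\Omega_0(1/50)$. Let $g$ be the restriction of $\cB_t(\chi_1G)$ to $\Lambda(h^{1-\e})$. With $Z=m_{y_w}(z)$ and $\xi=y-y_w$ we have $1+zy=(1+zy_w)(1+Z\xi)$. So the $w$-th term of $\cB_t(\chi_1G)(y)$ is
$$\frac{|t|}\pi\int|1+Z\xi|^{-2+2it}\tilde F_w(Z)\,dZ,\qquad\tilde F_w(Z)=P(z,y_w)\chi_1(z)F_w(z).$$
We have $\Delta_Z|1+Z\xi|^\lambda=\lambda^2|\xi|^2|1+Z\xi|^{\lambda-2}$. Using this $N/2$ times to integrate by parts, we see that the term is $O(h^{\e N-1}\la\xi\ra^{-2}\|F_w\|_{C^N})$ for $|\xi|\ge h^{1-\e}$. By unitarity, $\|\chi_1G-\cB_{-t}g\|_2\ll h^{\e N-1}A$. Both $\chi_1G$ and $\cB_{-t}g$ have gradient $O(h^{-2}A)$ on $\Omega$, so the pointwise bound follows.
\end{proof}

Given $\e$ and $N$, put
$$\|f\|_\Lambda=\|f\|_{L^2(\Lambda(h^{1-\e}))},\qquad\|f\|_*=\|f\|_\Lambda+h^3|f|_N.$$

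\begin{prop}\label{contr}
Let $\e>0$ be small, $N$ large in terms of $\e$, and $h$ small in terms of both. For $1-\e/10\le\sigma\le2$ and $f\in C^N(\Omega)$,
$$\|M_hf\|_*\le\tfrac12\|f\|_*,\qquad\|S_hM_hf\|_{(0)}\ll h^{-2\e}\|f\|_*.$$
\end{prop}
\begin{proof}
For $w\in W(h)$ we have $\psi_w(\Omega)\subset\Lambda(Kh)$. So $M_hf=M_h(\chi f)$, where $\chi$ equals $1$ on $\Lambda(Kh)$, is supported in $\Lambda(2Kh)$, and is smooth at scale $h$. Interpolation between $L^2$ and $H^N$ on balls of radius $h$ gives, for $N$ large,
\be\label{interp}
\|\chi f\|_{(15)}+h\sup_{\Lambda(Kh)}|f|\ll h^{-\e}\|f\|_\Lambda+h^{20}|f|_N .
\ee
By \eqref{W}, $M_h$ is a sum of $O(\log(1/h))$ products of two operators covered by Lemma \ref{ls}. That lemma also covers $S_h$. Hence
\be\label{L2}
\|M_hf\|_{(0)}+\|S_hM_hf\|_{(0)}\ll h^{-2\e}\|f\|_\Lambda+h^{19}|f|_N,
\ee
which contains the second claim.

If $r_w\ll h$, then $\|f\circ\psi_w\|_{C^N}\ll|f|_N$. So Lemma \ref{rep} applies to $G=M_hf$, with $A\ll h^{-1/2}|f|_N$ by \eqref{triv}. If $\e<\beta/3$, Theorem \ref{fup} and \eqref{L2} give
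$$\|M_hf\|_\Lambda\ll h^\beta\|M_hf\|_{(0)}+h^{19}|f|_N\ll h^{\beta/3}\|f\|_\Lambda+h^{19}|f|_N .$$
In $(h\partial)^jT_wf$, each term in which a derivative falls on $f\circ\psi_w$ gains a factor $h$. So by \eqref{triv} and \eqref{interp},
$$|M_hf|_N\ll h^{-1/2}\Big(\sup_{\Lambda(Kh)}|f|+h|f|_N\Big)\ll h^{-2}\|f\|_\Lambda+h^{1/2}|f|_N .$$
The last two estimates prove the first claim.
\end{proof}

\begin{cor}\label{cont}
For $y\in\Omega_0$, the function $\zeta(s,y)$ extends meromorphically to $\sigma>1/2$. Its poles lie in a discrete set independent of $y$, and near each point $s_0$ some $(s-s_0)^k\zeta(s,y)$ is bounded uniformly in $y$. There is $\eta_0>0$ such that $\zeta(s,y)\ll|t|^4$ for $1-\eta_0\le\sigma\le2$ and large $|t|$, uniformly in $y$.
\end{cor}
\begin{proof}
The continuation is obtained as for the Gauss map \cite{Ma}. Treat $z$ and $\bar z$ as independent variables, and let $L_s=\sum_\ell T_\ell$ act on bounded holomorphic functions on the interior of $\Omega\times\Omega$. This space contains $Q^{-s}$, because $|1+xz|>r|z|$ on $\Omega$. Every letter maps $\Omega\times\Omega$ into $\Omega_0\times\Omega_0$, so $L_s$ is a holomorphic family of compact operators for $\sigma>1/2$. The operator $1-L_2$ is invertible, since $\sum r_w^2<\infty$. The analytic Fredholm theorem, applied to $\zeta=(1-L_s)^{-1}Q^{-s}$, gives the first two claims.

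For fixed $h$, the identity $\zeta=S_h(1-M_h)^{-1}Q^{-s}$ extends from $\sigma>a$ to the range of Proposition \ref{contr} by analytic continuation. There it gives $\zeta\ll h^{-1/2}h^{-3}\|Q^{-s}\|_*\ll h^{-4}$.
\end{proof}

\section{A mean value theorem on the critical line}\label{s:mv}
In this section $s=1+it$, the form $Q$ is admissible, and
$$\tau=h^{1/2},\qquad\delta=h^{1-\e},\qquad0<\e<1/8.$$

\begin{thm}\label{mv}
There is $c>0$ such that, for every sufficiently small $\e$,
$$\int_{1/h\le|t|\le2/h}\|M_\tau Q^{-s}\|_\Lambda^2\,dt\ll_\e h^c .$$
\end{thm}

\subsection{Counting pairs of words}
Put $F_{wv}=\log(Q_w/Q_v)$. For $E\subset\Omega$ and $\delta'>0$ define
$$\Pi(\rho,\delta',E)=\frac{\rho^2}{\delta'}\sum_{w,v\in\cA_\rho}|\{z\in E:|F_{wv}(z)|\le\delta'\}|,\qquad\Pi(\rho)=\sup_Q\,\Pi(\rho,\rho^{4/3},\cG(\rho)\cap\Omega).$$
For $\rho\gg\tau$ let $\lambda=(\tau/\rho)^{1/2}$ and $E_\rho=\Lambda(3\delta)\cap B(0,3\lambda)$. Let $\chi_\rho$ be a cutoff which is supported in $E_\rho$, equals $1$ on $\Lambda(2\delta)\cap B(0,2\lambda)$, and is smooth at scale $\delta$. Put
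$$f_\rho=\chi_\rho\sum_{w\in W^\circ(\tau)\cap\cA_\rho}Q_w^{-s}.$$
Each $(h\partial)^jf_\rho$ is a polynomial in $ht$ whose coefficients have the form $\sum_wb_w(z)Q_w(z)^{-it}$, with $b_w\ll\rho1_{E_\rho}$. Majorize the indicator function of $|t|\le4/h$ by a function with spectrum in $[-h/2\pi,h/2\pi]$. This gives
\be\label{gal}
\int_{|t|\le4/h}\|f_\rho\|_{(k)}^2\,dt\ll_k\Pi(\rho,h,E_\rho)\le h^{-\e}\,\Pi(\rho,\delta,E_\rho).
\ee

\begin{lem}\label{comp}
There is an absolute $c>0$ such that, for $\rho\gg\tau$,
$$\Pi(\rho,\delta,E_\rho)\ll h^c+\min\big(\rho^{-3}h^{1/4},\ \rho^c(1+\Pi(\rho))\big).$$
\end{lem}
\begin{proof}
For $w,v\in\cA_\rho$ write $F=F_{wv}$ and $d=|y_w-y_v|$. By \eqref{grad} and \eqref{Qw}, there is $K_0$ such that
\be\label{nd}|\nabla F|\asymp d,\qquad|\nabla^2F|\ll d\qquad\text{on $\Omega$, if }d\ge K_0\rho.\ee

\emph{Pairs with $d<K_0\rho$.} There are $O(\rho^{-a})$ of them by \eqref{count}. Near $0$ the gasket lies between $\R$ and $C_0$, so $\cG\cap B(0,4\lambda)$ is covered by $O(1/\lambda)$ balls of radius $\lambda^2\gg\delta$. Lemma \ref{cov} gives $|E_\rho|\ll\delta^{2-a}(\tau/\rho)^{a-1/2}$. As $a-\frac12>2-a$, these pairs contribute
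$$\ll\rho^{2-a}\delta^{1-a}(\tau/\rho)^{2-a}\le h^{2-3a/2},$$
which is a positive power of $h$.

By \eqref{nd}, every other pair contributes $O(\rho^2\lambda/d)$. The total is $O(\rho^{1-2a}\lambda)=O(\rho^{-3}h^{1/4})$. For the second bound we may therefore assume that $\rho$ is small. Note that $\delta\ll\rho^{7/4}$. For each pair with $d\ge K_0\rho$ we compare
$$I=\delta^{-1}|\{z\in\Lambda(3\delta):|F|\le\delta\}|\quad\text{and}\quad I'=\rho^{-4/3}|\{z\in\cG(\rho)\cap\Omega:|F|\le\rho^{4/3}\}|.$$
We will show that $I\ll\rho^cI'$, apart from some pairs whose total contribution is $O(\rho^c)$.

\emph{Pairs with $K_0\rho\le d\le\rho^{1/100}$.} Cover the set defining $I$ by boundedly overlapping balls $B$ of radius $\rho/2$ centered in it. If $\delta/d\le\rho$, then $B\cap\{|F|\le\delta\}$ is covered by $O(\rho d/\delta)$ balls of radius $\delta/d$, and each meets $\Lambda(3\delta)$ in area $O(\delta^2d^{-a})$. If $\delta/d>\rho$, then $|B\cap\Lambda(3\delta)|\ll\delta^2(\rho/\delta)^a\le\delta\rho d^{1-a}$. In both cases $B$ contributes $O(\rho d^{1-a})$ to $I$. On the other hand $B\subset\cG(\rho)\cap\Omega$, so by \eqref{nd} it contributes $\gg\rho\min(\rho^{-1/3},d^{-1})$ to $I'$. Hence
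$$I\ll(\rho^{4/3-a}+d^{2-a})I'\ll\rho^cI'.$$

\emph{Pairs with $d>\rho^{1/100}$.} We may assume $I>0$. By \eqref{nd}, $D=\{Q_w=Q_v\}$ is a line or a circle of radius at least an absolute constant $c_0\le1/100$. Put $\delta_1=\rho/4$. Since $\delta/d=o(\delta_1^{3/2})$ and $\rho^{4/3}/d=o(\rho)$, integration along the normals to $D$ gives
$$I\ll d^{-1}|D\cap\Omega_0(c_0)\cap\cG(\delta_1^{3/2})|,\qquad I'\gg d^{-1}|D\cap\Omega_0(2c_0)\cap\cG(2\delta_1)|.$$
Lemma \ref{slice} gives $I\ll\rho^cI'$, unless an arc of $D\cap\Omega_0(2c_0)$ of length $c_0$ lies within $\rho$ of a circle $C$ of $\cG$. Call such pairs exceptional. Only finitely many circles $C$ can occur.

For an exceptional pair, $\rho Q_w-\rho Q_v=O(\rho)$ on an arc of $C\cap\Omega$ of length $\gg1$. Both $\rho Q_w$ and $\rho Q_v$ are bounded elements of the real four-dimensional space of functions $A_2|z|^2+2\Re(A_1z)+A_0$. Their discriminants $|A_1|^2-A_0A_2$ are equal, since the discriminant is invariant under $Q\mapsto Q_w$. Let $H$ be an element of discriminant $1$ which vanishes on $C$. Then $\rho Q_v=\rho Q_w+\xi H+O(\rho)$ with $\xi=O(1)$. Comparing discriminants gives $\xi(\xi+b)=O(\rho)$, where $b$ depends only on $w$ and $C$. So, given $w$ and $C$, the element $\rho Q_v$ lies in one of two balls of radius $O(\rho^{1/2})$. The same holds for $y_v$, because $\rho Q_v$ has $A_0\asymp1$ and $A_1/A_0=y_v+O(\rho)$.

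By \eqref{count} there are $O(\rho^{-3a/2})$ exceptional pairs, and each has $I\ll\rho^{-1/100}$. They contribute $O(\rho^{2-3a/2-1/100})=O(\rho^{0.03})$.
\end{proof}

\subsection{Induction on scales}
\begin{prop}\label{boot}
For every $\e'>0$ we have $\Pi(\rho)\ll_{\e'}\rho^{-\e'}$.
\end{prop}
\begin{proof}
We will show that, for all small $\rho_0$ and $\e$,
\be\label{ind}
\Pi(\rho_0)\ll_\e\rho_0^{-2\e}\Big(1+\max_{\rho\gg\rho_0^{2/3}}\Pi(\rho)\Big).
\ee
This suffices. Indeed, the infimum $\vartheta$ of the $b\ge0$ with $\Pi(\rho)\ll\rho^{-b}$ is finite by \eqref{count}, and \eqref{ind} gives $\vartheta\le2\vartheta/3$.

Fix a nonnegative $\phi\in C_c^\infty(0,\infty)$ such that $\phi(\rho_0Q_w)=1$ on $\Omega$ for all $w\in\cA_{\rho_0}$. Put $H_t=\sum_w\phi(\rho_0Q_w)Q_w^{-1-it}$. Only words with $r_w\asymp\rho_0$ occur in this sum. By the positivity of the Fej\'er kernel,
$$\Pi(\rho_0,\rho_0^{4/3},\cG(\rho_0)\cap\Omega)\ll\int_{|t|\le\rho_0^{-4/3}}\int_{\cG(\rho_0)\cap\Omega}|H_t|^2\,dz\,dt .$$
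We have $H_t\ll\rho_0^{1-a}$ and $|\cG(\rho_0)\cap\Omega|\ll\rho_0^{2-a}$. So the range $|t|\le\rho_0^{3a-4}$ contributes $O(1)$. Split the rest into dyadic ranges $1/h\le|t|\le2/h$, where
$$\rho_0^{4/3}\le h\le\rho_0^{4-3a}=\rho_0^{0.082}.$$

Fix such an $h$. Then $\tau\ge\rho_0^{2/3}$, so a word occurring in $H_t$ does not lie in $W^\circ(\tau)$. It factors uniquely as $wv$, with $w\in W^\circ(\tau)\cap\cA_\rho$ for some $\rho\gg\tau$, and $v\in\mathcal V_\rho$. Here $\mathcal V_\rho$ is the set of words made of a letter with $n^2\ge\rho/\tau$, then at most $13$ words from $W(h)$, then one word from $W^\circ(h)$. For a word which occurs, $r_v\ll\rho_0/\tau$. As $\rho_0^2/\tau\le h$, the map $\psi_v$ sends $\cG(\rho_0)\cap\Omega$ into $\Lambda(Kh)\cap B(0,2\lambda)$, where $\chi_\rho=1$.

We may thus insert the factor $\chi_\rho\circ\psi_v$ in each term. Write $\phi(x)=\int\tilde\phi(\xi)x^{-i\xi}d\xi$, with $\tilde\phi$ a Schwartz function. On $\cG(\rho_0)\cap\Omega$ we get
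$$H_t=\int\tilde\phi(\xi)\rho_0^{-i\xi}\sum_\rho\Big(\sum_{v\in\mathcal V_\rho}T_vf_\rho\Big)\Big|_{s=1+i(t+\xi)}\,d\xi .$$
By \eqref{triv} the sums are bounded by a fixed power of $1/h$, so the range $|\xi|>1/2h$ is negligible. In the remaining range, Lemma \ref{ls} and \eqref{W} give
$$\Big\|\sum_{v\in\mathcal V_\rho}T_vf_\rho\Big\|_{(0)}\ll(\log(1/h))^K\|f_\rho\|_{(140)}.$$
Now \eqref{gal} and Lemma \ref{comp} yield \eqref{ind}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mv}]
A letter with $n^2\ge\rho/\tau$ maps $\Lambda(\delta)$ into the set where $\chi_\rho=1$. So by \eqref{W}, on $\Lambda(\delta)$,
$$M_\tau Q^{-s}=\sum_{\rho\gg\tau}\ \sum_{\ell:\,n^2\ge\rho/\tau}T_\ell f_\rho .$$
By Lemma \ref{ls}, \eqref{gal}, Lemma \ref{comp} and Proposition \ref{boot}, the integral in the theorem is
$$\ll h^{-2\e}\Big(h^c+\max_\rho\min(\rho^{-3}h^{1/4},\rho^{c/2})\Big).$$
Use the first term of the minimum for $\rho\ge h^{1/24}$ and the second otherwise. The bracket is then bounded by a positive power of $h$ independent of $\e$, and the theorem follows.
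\end{proof}

\section{Application to counting}\label{s:count}
Implied constants may now depend on $\P$. By Lemma \ref{reduce} and Corollary \ref{cont}, $Z_\P$ is meromorphic in $\sigma>1/2$.

\subsection{Poles in the closed half-plane}
Let $\Gamma<\op{Isom}(\bH^3)$ be the full symmetry group of $\P$, and let $\Delta\ge0$ be the Laplacian on $L^2(\Gamma\ba\bH^3)$. By Lax and Phillips \cite{LP} and Kelmer, Kontorovich and Lutsko \cite{KKL}, the only eigenvalue of $\Delta$ is $\alpha(2-\alpha)$, and the rest of its spectrum lies in $[1,\infty)$.

\begin{prop}\label{poles}
The only pole of $Z_\P$ in $\sigma\ge1$ is a simple pole at $\alpha$.
\end{prop}
\begin{proof}
We use a formula of Edwards \cite[\S4]{Ed}, and recall its derivation so as to include the periodic case. Let $\Pi_C\subset\bH^3$ be the plane bounded by $C$. The planes $\Pi_C$, $C\in\P$, project to a surface $\mathcal S\subset\Gamma\ba\bH^3$. It has finite area, since the stabilizer of a circle is a lattice in the isometry group of its plane. It also has an embedded collar on the side of the discs of $\P$. By the trace inequality, $u\mapsto\int_{\mathcal S}u$ is bounded on $H^1(\Gamma\ba\bH^3)$. So there is $f_0\in L^2$ with $\int_{\mathcal S}u=\la(1+\Delta)^{1/2}u,f_0\ra$.

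Write points of $\bH^3$ as $(z,y)$ with $y>0$. If $\P$ is bounded, let $\Gamma_0$ be trivial, and let $\chi$ be a smooth compactly supported function on $\C\times[0,\infty)$ which equals $1$ on a large half-ball containing all the planes. In the periodic case assume $\Res(\P)=\cG$, let $\Gamma_0=\Z$ act by translations, and let $\chi$ be a smooth compactly supported function of $(\Im z,y)$ which equals $1$ for $|\Im z|+y\le3$. Put $v_s=\chi y^s$ and $f_s=(\Delta-s(2-s))v_s$. Let $V_s$ and $F_s$ be their sums over $\Gamma_0\ba\Gamma$.

We have $f_s=O_s(y^{\sigma+1})$. The closure of its support is compact modulo $\Gamma_0$ and misses the limit set. Hence $F_s$ is a holomorphic function of $s$ with values in $L^2(\Gamma\ba\bH^3)$ for $\sigma>0$. For $\sigma>2$ we have $v_s\in L^2(\Gamma_0\ba\bH^3)$, so $v_s$ is the integral of $f_s$ against the Green function. Summing over the group gives $V_s=(\Delta-s(2-s))^{-1}F_s$.

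For a circle of radius $r$ we have $\int_{\Pi_C}y^s=2\pi r^s/(s-1)$. Each of the two lines, if present, contributes $\int_0^\infty\chi y^{s-2}dy$, which is an entire function divided by $s-1$. Unfolding $\int_{\mathcal S}V_s$ thus shows that, up to a constant factor and the addition of an entire function, $Z_\P(s)$ equals
$$(s-1)\big\la(1+\Delta)^{1/2}(\Delta-1+(s-1)^2)^{-1}F_s,\,f_0\big\ra .$$
In $\sigma>1$ this has at most a simple pole at $\alpha$. The pole is present since $N_T(\P)\asymp T^\alpha$.

Now fix $t\in\R$ and let $\sigma\downarrow1$. At the point $1+\xi^2$ of the spectrum,
$$\frac{(\sigma-1)(s-1)}{\xi^2+(s-1)^2}=\frac{\sigma-1}2\Big(\frac1{s-1+i\xi}+\frac1{s-1-i\xi}\Big).$$
This stays bounded uniformly in $\xi$, even after multiplication by $(2+\xi^2)^{1/2}$, and it tends to $0$ unless $\xi^2=t^2$. As $1+t^2$ is not an eigenvalue, dominated convergence gives $(\sigma-1)Z_\P(\sigma+it)\to0$. So $1+it$ is not a pole.
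\end{proof}

\begin{proof}[Proof of Theorem \ref{strip}]
For large $|t|$ use Lemma \ref{reduce} and Corollary \ref{cont}. In the remaining bounded range of $t$, choose $\eta_1\le\eta_0$ so that the discrete set of Corollary \ref{cont} has no point with $1-\eta_1\le\sigma<1$. This choice does not depend on $\P$. Proposition \ref{poles} covers $\sigma\ge1$.
\end{proof}

\subsection{Splitting the series on the critical line}
\begin{prop}\label{split}
There is an absolute $c>0$ such that, for every large $U$, we can write $Z_\P=D_U+E_U$, where $D_U$ is holomorphic in $\sigma>1/2$ and
$$D_U(s)\ll U^{2(a-\sigma)}\quad(0.501\le\sigma\le1),\qquad\int_{U\le|t|\le2U}|E_U(1+it)|\,dt\ll U^{1-c}.$$
\end{prop}
\begin{proof}
By Lemma \ref{reduce} it suffices to split $\zeta(s,y)$, uniformly in $y\in\Omega_0$. Put $h=1/U$ and $\tau=h^{1/2}$. Define $\bar S_\tau$ and $\bar M_\tau$ in the same way as $S_\tau$ and $M_\tau$, but with all words reversed. For $\sigma>a$ the operator $\mathcal R=\sum_wT_w$ satisfies
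$$\mathcal R=S_\tau+\mathcal RM_\tau=\bar S_\tau+\bar M_\tau\mathcal R=S_h+S_hM_h(1-M_h)^{-1}.$$
Put $f_1=M_\tau Q^{-s}$ and $G=S_hM_h(1-M_h)^{-1}f_1$. Then $\zeta(s,y)=D_U+E_U$ with
$$D_U=(S_\tau+\bar S_\tau M_\tau+\bar M_\tau S_hM_\tau)Q^{-s}(y),\qquad E_U=\bar M_\tau G(y).$$
The bound for $D_U$ follows from \eqref{triv}, as $\tau h\tau=U^{-2}$. By Proposition \ref{contr}, the formula for $E_U$ remains valid for $s=1+it$ with $U\le|t|\le2U$.

For such $s$ we have $|f_1|_N\ll h^{-1/4}$, so Proposition \ref{contr} gives
$$\|G\|_{(0)}\ll h^{-2\e}(\|f_1\|_\Lambda+h^2),\qquad|(1-M_h)^{-1}f_1|_N\ll h^{-4}.$$
All words in $S_hM_h$ have $r_w\ll h$. So Lemma \ref{rep} applies to $G$ with $A\ll h^{-5}$, and for $z\in\Omega_0$,
$$G(z)=\frac{|t|}\pi\int_{\Lambda(h^{1-\e})}P(z,y')^{-s}g(y')\,dy'+O(h^{15}),\qquad\|g\|_2\le\|G\|_{(0)}.$$
Put $f_2=M_\tau P(\cdot,y)^{-s}$. By \eqref{dual}, the value of $\bar M_\tau P(\cdot,y')^{-s}$ at $y$ is $f_2(y')$. Therefore
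$$E_U=\frac{|t|}\pi\int f_2\,g+O(h)\ll h^{-1-2\e}(\|f_1\|_\Lambda+h^2)\|f_2\|_\Lambda+h .$$
Theorem \ref{mv} applies to both $f_1$ and $f_2$. By the Cauchy--Schwarz inequality, the integral of $|E_U|$ is $O(h^{c-1-2\e}+1)$. It remains to take $\e$ small.
\end{proof}

\subsection{Proof of Theorem \ref{m}}
Put $\e=T^{-0.306}$. Choose smooth functions $\phi_-\le1_{[0,1)}\le\phi_+$ on $[0,\infty)$ which agree with $1_{[0,1)}$ outside $[1-\e,1+\e]$ and are smooth at scale $\e$. Let $\phi$ be either of them and $\tilde\phi(s)=\int_0^\infty\phi(x)x^{s-1}dx$. Then $\tilde\phi(\alpha)=1/\alpha+O(\e)$, and $\tilde\phi(s)\ll_k|s|^{-1}(1+\e|s|)^{-k}$ for $1/2\le\sigma\le2$. By Mellin inversion and Theorem \ref{strip},
$$\sum_C\phi\Big(\frac{\op{Curv}(C)}T\Big)=c_\P T^\alpha+O(T^{\alpha-0.306})+\frac1{2\pi i}\int_{\sigma=1}Z_\P(s)\tilde\phi(s)T^s\,ds,$$
where $\alpha c_\P$ is the residue at $\alpha$. Note that $\alpha-0.306<1$.

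Put $V=T^{\eta_1/10}$ and $m(s)=\exp((s-1)^2/V^2)$, and insert $1=m+(1-m)$ in the integral. In the part containing $m$ we move the contour to $\sigma=1-\eta_1$. By Theorem \ref{strip} this part is $O(T^{1-\eta_1}V^4)$.

In the other part we use $1-m(s)\ll\min(1,|s|^2/V^2)$ for $1/2\le\sigma\le1$. The range $|t|\le V^{1/6}$ contributes $O(T/V)$. The range $|t|\ge T^{0.307}$ contributes $O(1)$, by the decay of $\tilde\phi$. Split what remains into dyadic ranges $U\le|t|\le2U$ with $V^{1/6}\le U\le T^{0.307}$, and apply Proposition \ref{split}.

The term $E_U$ contributes $O(TU^{-c})$. For $D_U$ we move each of the two segments to $\sigma=0.501$. Since $U^2<T$, the horizontal sides contribute $O(TU^{2a-3})$. The vertical sides contribute
$$\ll T^{0.501}U^{2(a-0.501)}\le T^{0.501+1.61\cdot0.307}\le T^{0.996}.$$
Summing over $U$, we find that both smoothed counts equal $c_\P T^\alpha+O(T^{1-\eta})$ for an absolute $\eta>0$. Hence so does $N_T(\P)$. Finally, $c_\P=c_A\mathcal H^\alpha(\Res(\P))$ by comparison with the main term in \cite[Theorem 1.1]{LO}.\qed

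\end{document}
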